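\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Tm}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\db}{\bar\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}

\title{On uniqueness and ghosts for the non-abelian Radon transform on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-abelian Radon transform on the plane determines a connection and a Higgs field up to gauge when they are small, or smooth and compactly supported. It fails to do so in general, because of polynomially decaying invisible pairs, or ``ghosts''. We prove that uniqueness holds for all rapidly decreasing pairs, and in particular on the Schwartz class. This follows from a support theorem of Helgason type, valid for bounded measurable complex coefficients of any size. No fixed polynomial rate of decay would suffice.

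We then show that every continuous short-range ghost is a soliton: its transport solution is rational in the direction variable, and the pair is gauge equivalent to one with rational coefficients. More generally, all continuous short-range pairs sharing their transform with a small one are obtained from it by a B\"acklund transformation which is rational in the direction variable.
\end{abstract}

\section{Introduction}

Several inverse problems lead to integrating a matrix differential equation along straight lines. Examples are polarimetric neutron tomography \cite{Desai}, inverse scattering for Yang--Mills potentials \cite{Eskin}, and Ward's integrable chiral model \cite{Ward,DTU}. Write $x\in\Cm\cong\Rm^2$ for the position and $z\in\Tm=\{|z|=1\}$ for the direction. A \emph{pair} is a function
\[
\A(x,z)=z^{-1}A_{-1}(x)+A_0(x)+zA_1(x),
\]
where the $A_k$ are Borel functions with values in complex $n\times n$ matrices. The terms $A_{\pm1}$ represent a connection and $A_0$ a Higgs field. We fix $\eps\in(0,1)$, and all pairs are assumed to be \emph{short-range}:
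\[
|A_k(x)|\le C\jx^{-1-\eps},\qquad \jx:=(1+|x|^2)^{1/2}.
\]
Let $X$ denote differentiation along the line $t\mapsto x+tz$. The \emph{non-abelian Radon transform} $S_\A$ is defined by
\begin{equation}\label{eq:U}
(X+\A)U_\A=0,\qquad \lim_{t\to-\infty}U_\A(x+tz,z)=I,\qquad S_\A:=\lim_{t\to+\infty}U_\A(x+tz,z).
\end{equation}
For $n=1$ and $A_{\pm1}=0$, it is the exponential of minus the usual Radon transform. It is unchanged by the gauge transformations
\begin{equation}\label{eq:gauge}
\A\mapsto g^{-1}Xg+g^{-1}\A g,\qquad g:\Cm\to GL(n,\Cm),\quad g\to I\text{ at infinity},
\end{equation}
and one asks whether these account for all of its lack of injectivity.

Uniqueness under smallness assumptions goes back to \cite{Vertgeim,Sharafutdinov,FU}. Novikov \cite{Novikov} treated decaying pairs on the whole space. He proved global uniqueness in dimension three and higher, and uniqueness near zero in the plane. He also found that global uniqueness fails in the plane: Ward solitons provide \emph{ghosts}, that is, nontrivial pairs with $S_\A\equiv I$. Eskin \cite{Eskin} then proved global uniqueness for smooth, compactly supported pairs. His treatment of exponentially decreasing potentials in the same article requires an additional hypothesis, namely the existence of normalized holomorphic solutions on the whole plane. The compactly supported theory extends to simple surfaces \cite{PSU,PS}, and smooth unitary pairs have been treated on asymptotically hyperbolic spaces \cite{Grebnev,EG}. To our knowledge, uniqueness on the Euclidean plane has remained open for large pairs between compact support and polynomial decay. Large pairs of low regularity were not covered either (see \cite[Sec.~4]{Desai}).

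The second question is to identify the ghosts. Solitons are defined by the property that the solution of \eqref{eq:U} is rational in $z$, and they are constructed by B\"acklund transformations in \cite{DT,DTU}. Anand \cite{Anand} related the condition $S_\A\equiv I$, under additional regularity at infinity, to holomorphic bundles on a compact surface, and suggested that it should hold for pure solitons only. On closed negatively curved surfaces, a counterpart of this statement is due to Paternain \cite{Paternain}.

\medskip
In the present article we answer both questions. We first show that two pairs whose difference is rapidly decreasing, and whose transforms agree on the lines missing a compact convex set, are gauge equivalent outside that set (Theorem~\ref{thm:support}). No smallness, regularity or unitarity is required. We then prove that every continuous ghost is rational in $z$ and, up to gauge, rational in $x$ as well (Theorem~\ref{thm:ghost}). The first half of this statement extends to the whole fiber of the transform through any small continuous pair (Theorem~\ref{thm:backlund}).

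Both arguments study the negative Fourier modes in $z$ of a transport solution, in the spirit of the $A$-analytic functions of \cite{ABK}. For the support theorem we use holomorphic integrating factors, as in \cite{Novikov,Eskin,SU}. Ghosts obstruct the existence of normalized factors on the whole plane, so we construct them only near infinity and on small discs. For the classification, we let the shift in frequency act on the space spanned by the successive tails of the Fourier series, and prove that this space is finite dimensional. The poles of the solution are then eigenvalues of the shift. The main step excludes spectrum on $\Tm$, by gauging the difference of the two pairs away in one direction at a time.

\paragraph{Outline.} Section~\ref{sec:fourier} sets notation and treats unique continuation without attenuation. Section~\ref{sec:hif} constructs the resolvents and integrating factors. The support theorem is proved in Section~\ref{sec:support}, and ghosts are classified in Section~\ref{sec:ghosts}. Section~\ref{sec:examples} gives examples showing that the decay assumption is sharp.

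\section{Fourier analysis on the unit circle bundle}\label{sec:fourier}

With $\partial=\partial/\partial x$ and $\db=\partial/\partial\bar x$, we have $X=z\partial+z^{-1}\db$. We set
\[
D=D_z:=zX=\db+z^2\partial,\qquad a:=z\A,\qquad b:=z\B.
\]
These are polynomials in $z$, and $D_z$ is elliptic for $|z|\neq1$. By Gronwall's inequality, $U_\A$ and $U_\A^{-1}$ are bounded. A function is \emph{rapidly decreasing} if its product with $\jx^m$ is bounded for every $m$. No condition on derivatives is implied.

For a function $w=\sum_k w_k(x)z^k$, let $\Pi w:=\sum_{k<0}w_kz^k$. We call $w$ \emph{holomorphic} if $\Pi w=0$, and \emph{of degree at most $d$} if $w_k=0$ for $|k|>d$. The projection $\Pi$ is bounded on $L^p(\Tm)$ for $1<p<\infty$, and a product of two holomorphic elements of $L^2(\Tm)$ is holomorphic.

Let $O\subset\Cm$ be open and $w\in L^2_{loc}(O\times\Tm)$. To say that $Dw$ is holomorphic in $O$ means that
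\begin{equation}\label{eq:chain}
\db w_k+\partial w_{k-2}=0\quad\text{in }\mathcal D'(O),\qquad k<0.
\end{equation}
In that case, truncating at a frequency $j<0$ gives
\begin{equation}\label{eq:comm}
X\Big(\sum_{i\ge0}w_{j-2i}z^{j-2i}\Big)=z^{j+1}\partial w_j.
\end{equation}
This is a form of the commutator formula for the shifted Hilbert transforms \cite[Lemma 4.1]{Monard}.

We will use Helgason's support theorem \cite[Ch.~I]{Helgason}: \emph{a continuous, rapidly decreasing function whose integrals vanish on all lines at distance greater than $\rho$ from the origin vanishes for $|x|>\rho$.}

\begin{lemma}\label{lem:free}
Let $w\in L^2_{loc}(O\times\Tm)$ satisfy \eqref{eq:chain}.
\begin{itemize}
\item[(i)] If $O=\{|x|>\rho\}$ and $\jx^mw\in L^2(O\times\Tm)$ for every $m$, then $\Pi w=0$ in $O$.
\item[(ii)] If $\Pi w=0$ in $O\setminus\overline B$ for some open disc $B$, then $\Pi w=0$ near every point of $O\cap\partial B$.
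\end{itemize}
\end{lemma}

\begin{proof}
{\bf Proof of (i).} After mollifying in $x$ and increasing $\rho$ by an arbitrarily small amount, we may assume that $w$ is smooth with values in $L^2(\Tm)$, and rapidly decreasing together with its derivatives. Fix $j<0$. By \eqref{eq:comm} and Fubini's theorem, $\partial w_j$ integrates to zero on almost every line at distance greater than $\rho$ from the origin. By continuity, this holds on every such line. Helgason's theorem gives $\partial w_j=0$ in $O$. Thus $w_j$ is antiholomorphic in $x$ and rapidly decreasing, so it vanishes.

\medskip\noindent
{\bf Proof of (ii).} We use the moment method of Strichartz \cite{Strichartz}. Let $x_1\in O\cap\partial B$, and write $x=x_1+e^{i\theta}(t+iy)$, where the $y$-axis is the inner normal to $B$. For small $\eta>0$, the cap $\overline B\cap\{y\le\eta\}$ lies in $O$. Extending the $w_k$, $k<0$, by zero, we obtain functions on $\{y<\eta\}$ which are supported in this cap and satisfy
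\[
e^{i\theta}(\partial_t+i\partial_y)w_k+e^{-i\theta}(\partial_t-i\partial_y)w_{k-2}=0.
\]
Set $\mu_{k,l}(y):=\int t^lw_k\,dt$. Suppose that $l=0$, or that $\mu_{k,l-1}=0$ for all $k<0$. Then $e^{i\theta}\mu_{k,l}-e^{-i\theta}\mu_{k-2,l}$ has zero derivative. It vanishes for $y<0$, hence identically. The $L^2$ norms of $\mu_{k,l}$ and $\mu_{k-2,l}$ are therefore equal. Since these norms are square summable in $k$, they are all zero. By induction every moment vanishes, so $w_k=0$ for $y<\eta$.
\end{proof}

\section{Resolvents and holomorphic integrating factors}\label{sec:hif}

Fix $p>2/\eps$, so that $p>2$, and define the Banach spaces
\[
\X:=\{w:\jx^{-2/p}w\in L^p(\Cm)\},\qquad \Y:=\{h:\jx h\in L^p(\Cm)\},
\]
together with $\bX:=L^p(\Tm;\X)$ and $\bY:=L^p(\Tm;\Y)$. Note that $\jx^{-\eps}\in\X$ and $\jx^{-1-\eps}\in\Y$. For a polynomial $c=\sum_jc_j(x)z^j$, we put
\[
|c|_*:=\sup_x\ \jx^{1+2/p}\sum_j|c_j(x)|.
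\]
For $|z|\le1$, this bounds the norm of multiplication by $c$ from $\X$ to $\Y$. The short-range condition gives
\begin{equation}\label{eq:tail}
|a\,1_{|x|>\rho}|_*=O(\rho^{2/p-\eps})\to0\qquad(\rho\to\infty).
\end{equation}

We will use the following form of Liouville's theorem. For $|z|<1$, the solutions of $D_zw=0$ are the holomorphic functions of $\zeta=x-z^2\bar x$. If such an entire function is a sum of elements of $\X$ and of products of two such elements, then its mean modulus on $\{\rho<|x|<2\rho\}$ tends to zero. Hence it vanishes.

The next lemma records uniform bounds for the resolvents used in \cite{Novikov,Eskin}.

\begin{lemma}\label{lem:R}
There are uniformly bounded operators $R_z:\X\leftarrow\Y$, $|z|\le1$, such that $D_zR_z=\mathrm{Id}$ and the following hold.
\begin{itemize}
\item[(i)] For $|z|<1$, $R_z$ is convolution with $(\pi(x-z^2\bar x))^{-1}$, and depends holomorphically on $z$.
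\item[(ii)] For $z\in\Tm$ and $h\in\Y$, $R_{rz}h\to R_zh$ in $\X$ as $r\uparrow1$.
\item[(iii)] If $z\in\Tm$, $D_zw\in\Y$, and $w$ tends to zero at both ends of the lines with direction $z$, then $w=R_zD_zw$.
\end{itemize}
In particular, $(Rh)(z):=R_zh(z)$ defines a bounded operator $\bY\to\bX$ which preserves holomorphic elements.
\end{lemma}

\begin{proof}
Write $z=re^{i\theta}$ and $x=e^{i\theta}(t+iy)$. Then
\[
D_z=\kappa(\partial_t+i\beta\partial_y),\qquad \kappa=e^{i\theta}\frac{1+r^2}{2},\qquad \beta=\frac{1-r^2}{1+r^2}.
\]
Let $\mathcal P_s$ be the Poisson semigroup in $y$, and let $Q_\pm$ be the projections onto positive and negative frequencies in $y$. Define
\begin{equation}\label{eq:R}
\kappa R_zh(t):=\int_{-\infty}^t\mathcal P_{\beta(t-\tau)}Q_-h(\tau)\,d\tau-\int_t^\infty\mathcal P_{\beta(\tau-t)}Q_+h(\tau)\,d\tau.
\end{equation}
Taking the Fourier transform in $y$ shows that $D_zR_zh=h$. The operators $\mathcal P_sQ_\pm$ are uniformly bounded on $L^p(\Rm)$, so that
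\[
\sup_t\|R_zh(t)\|_{L^p(\Rm)}\le C\int\|h(\tau)\|_{L^p(\Rm)}\,d\tau\le C\|h\|_\Y.
\]
Since $\int\langle t\rangle^{-2}dt<\infty$, this gives the uniform bound into $\X$.

Statement (ii) follows from \eqref{eq:R} by dominated convergence. For (i), let $h\in C_c^\infty$. The convolution is another solution of $D_zw=h$ in $\X$, so it equals $R_zh$ by Liouville's theorem. Holomorphy follows from the kernel and the uniform bound. For (iii), let $h=D_zw$. Then $\kappa w(t)=\int_{-\infty}^th=-\int_t^\infty h$. Applying $Q_-$ to the first expression and $Q_+$ to the second gives \eqref{eq:R} with $\beta=0$.

Finally, (i) and (ii) show that $R(z^jh)$ is holomorphic for $j\ge0$ and $h\in\Y$. These elements span a dense subspace of the holomorphic elements of $\bY$.
\end{proof}

\begin{lemma}\label{lem:hif}
If $|a|_*$ is small enough, there are holomorphic matrix functions $F,\widetilde F\in I+L^\infty(\Tm;\X)$ such that
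\[
DF=-aF,\qquad D\widetilde F=\widetilde Fa,\qquad \widetilde FF=I.
\]
They extend to $|z|<1$, where they satisfy the same identities and belong to $I+\X$ and to $W^{1,p}_{loc}$.
\end{lemma}

\begin{proof}
Solve $F-I=-R_z(aF)$ and $\widetilde F-I=R_z(\widetilde Fa)$ in $\X$ by Neumann series, uniformly for $|z|\le1$. The solutions are bounded and holomorphic in $|z|<1$, and converge radially to their values on $\Tm$. For $|z|<1$, ellipticity puts them in $W^{1,p}_{loc}$, and $D_z(\widetilde FF)=0$. Liouville's theorem gives $\widetilde FF=I$, and this identity passes to the radial limit.
\end{proof}

For an arbitrary pair, Lemma~\ref{lem:hif} provides integrating factors on two kinds of sets. By \eqref{eq:tail}, it applies to $a1_{|x|>\rho}$ for large $\rho$, and gives factors \emph{near infinity}. For small $\rho$, it applies to $\rho\,a(x_1+\rho x,z)1_{|x|<1}$. After rescaling, this gives factors \emph{near any point} $x_1$.

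\section{A support theorem for rapidly decreasing pairs}\label{sec:support}

Throughout this section, $K\subset\Cm$ is compact and convex, possibly empty, and $\Omega:=\Cm\setminus K$.

\begin{theorem}\label{thm:support}
Let $\A,\B$ be pairs such that $\A-\B$ is rapidly decreasing. Suppose that $S_\A=S_\B$ on almost every oriented line missing $K$. Then there is a locally Lipschitz map $g:\Omega\to GL(n,\Cm)$, with $g^{-1}$ bounded and $g-I$ rapidly decreasing, such that
\[
\B=g^{-1}Xg+g^{-1}\A g\qquad\text{a.e. on }\Omega\times\Tm.
\]
\end{theorem}

As usual (see \cite{PSU}), this reduces to a statement about the attenuated transform
\[
I_\A f(x,z):=\int_\Rm(U_\A^{-1}f)(x+tz,z)\,dt,\qquad f:\Cm\times\Tm\to\Cm^n.
\]

\begin{theorem}\label{thm:linear}
Let $\A$ be a pair, and let $f$ be rapidly decreasing and of degree at most $d$. Suppose that $I_\A f=0$ on almost every oriented line missing $K$. Then $(X+\A)u=-f$ on $\Omega\times\Tm$ for some rapidly decreasing $u$ of degree at most $d-1$. If $d=0$, then $f=0$ a.e. on $\Omega$.
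\end{theorem}

Both theorems follow from a unique continuation property for holomorphy.

\begin{proposition}\label{prop:ucp}
Let $w$ and $h$ be rapidly decreasing on $\Omega\times\Tm$, with $(D+a)w=h$. If $h$ is holomorphic, then so is $w$.
\end{proposition}

\begin{proof}
Let $O\subset\Omega$ be an open set carrying integrating factors $F,\widetilde F$. For almost every $z\in\Tm$, both $\widetilde F$ and $w$ are locally absolutely continuous along almost every line with direction $z$. Hence $D(\widetilde Fw)=\widetilde Fh$ in $O$, and $\widetilde Fw$ satisfies \eqref{eq:chain}. Since $F$ and $\widetilde F$ are holomorphic and inverse to each other, for almost every $x\in O$ we have
\begin{equation}\label{eq:equiv}
\Pi w(x,\cdot)=0\iff\Pi(\widetilde Fw)(x,\cdot)=0.
\end{equation}

First take $O=\{|x|>\rho\}$ with $\rho$ large. H\"older's inequality gives $\jx^m\widetilde Fw\in L^2(O\times\Tm)$ for every $m$. By Lemma~\ref{lem:free}(i) and \eqref{eq:equiv}, the support $\Sigma\subset\Omega$ of $\Pi w$ is bounded.

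Suppose that $x_0\in\Sigma$. Since $K$ is convex, there is an open disc $B_0\supset K$ with $x_0\notin\overline{B_0}$. The set $\Sigma\setminus B_0$ is compact, so it contains a point $x_1$ farthest from the center of $B_0$. Let $B$ be the concentric disc with $x_1\in\partial B$. Then $\Pi w=0$ outside $\overline B$. Take for $O$ a small disc around $x_1$. By Lemma~\ref{lem:free}(ii) and \eqref{eq:equiv}, $\Pi w$ vanishes near $x_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For $x\in\Omega$, at least one of the two half-lines $x\pm\Rm_+z$ misses $K$. We set
\begin{equation}\label{eq:u}
u:=U_\A\int_0^\infty(U_\A^{-1}f)(x+tz,z)\,dt
\qquad\text{or}\qquad
u:=-U_\A\int_{-\infty}^0(U_\A^{-1}f)(x+tz,z)\,dt,
\end{equation}
using the first formula whenever the forward half-line misses $K$, and the second otherwise. A single formula is used on each component of the intersection of a line with $\Omega$. Hence $(X+\A)u=-f$ on $\Omega\times\Tm$.

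By assumption, the two formulas agree on almost every line missing $K$. For large $|x|$, we may therefore always use the half-line pointing away from the origin. On it, $|x+tz|^2\ge|x|^2+t^2$, so $u$ is rapidly decreasing.

Now shift frequencies by setting $w:=z^{d-1}u$. Then $(D+a)w=-z^df$ is holomorphic, and Proposition~\ref{prop:ucp} gives $u_k=0$ for $k\le-d$. The same argument for the complex conjugate equation gives $u_k=0$ for $k\ge d$. When $d=0$, this means that $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Consider the pair $\mathcal EW:=\A W-W\B$, acting on matrices. Then $U_{\mathcal E}W=U_\A WU_\B^{-1}$. For $f:=\A-\B$, we have $U_{\mathcal E}^{-1}f=X(U_\A^{-1}U_\B)$, and so
\[
I_{\mathcal E}f=S_\A^{-1}S_\B-I.
\]
Theorem~\ref{thm:linear} with $d=1$ shows that the function $u$ in \eqref{eq:u} is independent of $z$. The matrix $g:=I+u$ satisfies $Xg+\A g-g\B=0$, so its gradient is bounded. The two formulas in \eqref{eq:u} give $g=U_\A S_\A^{-1}S_\B U_\B^{-1}$ and $g=U_\A U_\B^{-1}$, respectively. Hence $g$ has a bounded inverse.
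\end{proof}

Taking $K=\emptyset$ and differentiating the equation $Xg=g\B-\A g$, we obtain:

\begin{corollary}
Two pairs with Schwartz coefficients have the same non-abelian Radon transform if and only if they are related by a gauge transformation \eqref{eq:gauge} with $g-I$ in the Schwartz class.
\end{corollary}

\section{The classification of ghosts}\label{sec:ghosts}

\subsection{Statement of the results}

We say that a function $G$ on $\Cm\times\Tm$ is \emph{rational in $z$} if
\[
q(z)G(x,z)=\sum_{j=0}^mG_j(x)z^j,
\]
where $q$ is a scalar polynomial with no zeros on $\Tm$, and neither $q$ nor $m$ depends on $x$.

\begin{theorem}\label{thm:backlund}
There is $\delta>0$, depending only on $n$, $\eps$ and $p$, with the following property. Let $\A,\B$ be continuous pairs with $|z\B|_*\le\delta$. Then $S_\A=S_\B$ if and only if there is a continuous map $G:\Cm\times\Tm\to GL(n,\Cm)$, rational in $z$, such that
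\begin{equation}\label{eq:G}
XG+\A G-G\B=0,\qquad G\to I\text{ as }|x|\to\infty.
\end{equation}
\end{theorem}

No smallness is required of $\A$. When $\B=0$, the dependence on $x$ is rational as well.

\begin{theorem}\label{thm:ghost}
Let $\A$ be a continuous pair with $S_\A\equiv I$. Then $U_\A$ is rational in $z$, and
\[
U_\A(x,z)=g(x)\Psi(x,z),
\]
where $g\in C^1(\Cm;GL(n,\Cm))$ tends to $I$ at infinity, and $\Psi$ is a rational function of $(\operatorname{Re}x,\operatorname{Im}x,z)$ with no singularities on $\Cm\times\Tm$. In particular, $\A$ is gauge equivalent to the pair $-(X\Psi)\Psi^{-1}$, whose coefficients are rational.
\end{theorem}

\subsection{Study of the shift operator}

If $G$ satisfies \eqref{eq:G}, then $GU_\B=U_\A$, and so $S_\A=S_\B$. Conversely, assume that $S_\A=S_\B$ and set $G:=U_\A U_\B^{-1}$. This function is continuous, solves the equation in \eqref{eq:G}, and tends to $I$ at both ends of every line. Integrating along the half-line pointing away from the origin, we see that $u:=G-I$ satisfies
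\begin{equation}\label{eq:uG}
(D+E)u=b-a,\qquad |u|\le C\jx^{-\eps},\qquad\text{where } EW:=aW-Wb.
\end{equation}
In particular $u\in\bX$. Define
\[
\N:=\overline{\{\Pi(\varphi u):\varphi\in\Cm[z]\}}\subset\bX,\qquad Lv:=\Pi(zv).
\]
The shift $L$ preserves $\N$, since $L\Pi(\varphi u)=\Pi(z\varphi u)$. Its powers $L^j=\Pi z^j$ are uniformly bounded. Theorem~\ref{thm:backlund} will follow from the next statement.

\begin{proposition}\label{prop:finite}
If $\delta$ is small enough, then $\N$ is finite dimensional, and the eigenvalues of $L|_\N$ lie in the open unit disc.
\end{proposition}

The proof requires an estimate on the unit circle, which we establish afterwards.

\begin{lemma}\label{lem:circle}
If $\delta$ is small enough, then for every $z_0\in\Tm$ there is $C$ such that $\|v\|_\bX\le C\|(L-z_0)v\|_\bX$ for all $v\in\N$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
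The spectrum of $L|_\N$ lies in the closed unit disc. A spectral point on $\Tm$ would be a boundary point of the spectrum, hence an approximate eigenvalue. Lemma~\ref{lem:circle} excludes this. Therefore
\[
\|L^j|_\N\|\le Cr_1^j\qquad\text{for some } r_1<1.
\]
Fix $r_2\in(r_1,1)$. Since $v_{-j}=(L^{j-1}v)_{-1}$, each $v\in\N$ extends to an $\X$-valued holomorphic function $v(z)=\sum_{j\ge1}v_{-j}z^{-j}$ on $|z|>r_1$. It satisfies $\|v(z)\|_\X\le C\|v\|_\bX$ for $|z|\ge r_2$.

We claim that every coefficient map $\N\ni v\mapsto v_{-j}\in\X$ is compact. By \eqref{eq:uG} and Lemma~\ref{lem:R}(iii),
\[
\varphi u=R\big(\varphi(b-a)-E\varphi u\big).
\]
Since $R$ and $E$ preserve holomorphic elements, $v=\Pi(\varphi u)$ satisfies $v=-\Pi R(Ev)$. By continuity, this identity holds on all of $\N$. The function $z\mapsto R_zE(z)v(z)$ is holomorphic on $r_1<|z|<1$, is bounded near $\Tm$, and has the expected radial limits. Moving the contour, we obtain
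\begin{equation}\label{eq:contour}
v_{-j}=-\frac1{2\pi i}\oint_{|z|=r_2}R_zE(z)v(z)\,z^{j-1}\,dz.
\end{equation}
For $|z|<1$, the operator $R_zE(z)$ is compact on $\X$. Indeed, by \eqref{eq:tail} we may assume that $E$ has compact support. Then $R_zE(z)$ maps bounded sets to sets which are bounded in $W^{1,p}_{loc}$ and uniformly $O(|x|^{-1})$ at infinity, and Rellich's theorem applies. The integrand in \eqref{eq:contour} is thus a norm-continuous family of compact operators applied to $v$. This proves the claim.

Choose $N$ such that $\|L^N|_\N\|\le1/2$. From $v=\sum_{j=1}^Nv_{-j}z^{-j}+z^{-N}L^Nv$, we get
\[
\|v\|_\bX\le C\sum_{j=1}^N\|v_{-j}\|_\X,\qquad v\in\N.
\]
By the claim, the unit ball of $\N$ is compact, so $\N$ is finite dimensional.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circle}]
{\bf Step 1: a gauge adapted to the direction $z_0$.} We show that for every $\eta>0$ there is a smooth map $g:\Cm\to GL(n,\Cm)$, equal to $I$ outside a compact set, such that
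\begin{equation}\label{eq:g}
\|g^{\pm1}\|_\infty\le C_0,\qquad |(D_{z_0}+E(z_0))g|_*\le\eta,
\end{equation}
with $C_0$ independent of $\eta$. Let $\chi\in C_c^\infty(\Cm;[0,1])$ equal $1$ on the unit disc, let $\chi_\rho:=\chi(\cdot/\rho)$, and set $g_\rho:=I+\chi_\rho u(\cdot,z_0)$. Since $G^{\pm1}$ are bounded and $u\to0$ at infinity, $g_\rho^{\pm1}$ are uniformly bounded for large $\rho$. By \eqref{eq:uG},
\[
(D_{z_0}+E(z_0))g_\rho=(1-\chi_\rho)(a-b)(\cdot,z_0)+(D_{z_0}\chi_\rho)\,u(\cdot,z_0).
\]
The right-hand side is supported in $|x|\ge\rho$ and is $O(\jx^{-1-\eps})$, uniformly in $\rho$. Its norm $|\cdot|_*$ therefore tends to zero. For fixed $\rho$, the functions $g_\rho-I$ and $D_{z_0}g_\rho$ are continuous and compactly supported. A sufficiently fine mollification of $g_\rho$, with $\rho$ large, thus satisfies \eqref{eq:g}.

\medskip\noindent
{\bf Step 2: the estimate.} By density, we may take $v=\Pi(\varphi u)$. Set $w:=g^{-1}\varphi u$, so that $v=g\,\Pi w$. A direct computation gives
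\[
Dw=g^{-1}\varphi\,(b-a)-[b,w]-c\,\varphi u,\qquad c:=g^{-1}(Dg+ag-gb)g^{-1}.
\]
Here $c$ is a polynomial in $z$. Write $c=c_0+(z-z_0)c_1$, where $c_0=c(\cdot,z_0)$. Then $|c_0|_*\le C_0^2\eta$ and $|c_1|_*<\infty$. Modulo holomorphic elements of $\bY$, we have
\[
Dw\equiv-[b,\Pi w]-c_0v-c_1(L-z_0)v.
\]
Since $w$ tends to zero at infinity, $w=RDw$. Applying $\Pi$, we obtain
\[
\|\Pi w\|_\bX\le C_1\big(\delta\|\Pi w\|_\bX+C_0^2\eta\|v\|_\bX+|c_1|_*\|(L-z_0)v\|_\bX\big),
\]
where $C_1$ depends only on $n$ and $p$. Take $\delta\le1/(2C_1)$ to absorb the first term. Since $\|v\|_\bX\le C_0\|\Pi w\|_\bX$, a small choice of $\eta$ absorbs the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:backlund}]
Let $q_1$ be the minimal polynomial of $L|_\N$, with $q_1=1$ if $\N=0$. It has no zeros on $\Tm$, and $\Pi(q_1u)=q_1(L)\Pi u=0$. Thus $q_1G$ is holomorphic. The same argument for the conjugate pairs gives a polynomial $q_2$, with no zeros on $\Tm$, such that $q_2\overline G$ is holomorphic. On $\Tm$, set
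\[
q(z):=q_1(z)\,z^{\deg q_2}\,\overline{q_2(z)}.
\]
This is a polynomial with no zeros on $\Tm$, and the Fourier modes of $qG$ lie between $0$ and $\deg q_1+\deg q_2$.
\end{proof}

\subsection{Rationality in the space variable}

We now take $\B=0$. We first need formal solutions of polynomial growth near a given value of $z$.

\begin{lemma}\label{lem:formal}
Let $|z_0|<1$ and $N\ge1$. There is a matrix function $F=\sum_{j<N}F_j(x)(z-z_0)^j$ such that
\[
(D_z+a)F=O((z-z_0)^N),
\]
where each $F_j\in W^{1,p}_{loc}$ has polynomial growth, and $F_0$ is everywhere invertible.
\end{lemma}

\begin{proof}
Let $\T$ be the space of $h\in L^p_{loc}$ such that $\|h\|_{L^p(|x|<\rho)}$ grows at most polynomially in $\rho$, and put $\zeta=x-z_0^2\bar x$. If $w$ and $D_{z_0}w$ belong to $\T$, interior elliptic estimates give $\nabla w\in\T$. Since $p>2$, $w$ is then continuous and of polynomial growth. Moreover, for $h\in\T$, the equation $D_{z_0}w=h$ has the solution
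\[
w=R_{z_0}(h1_{|x|\le1})+\zeta^mR_{z_0}(\zeta^{-m}h1_{|x|>1})\in\T,\qquad m\text{ large}.
\]

Lemma~\ref{lem:hif} gives invertible solutions of $(D_{z_0}+a(z_0))F=0$ near every point of $\Cm$. It also gives such a solution $F_\infty$ near infinity, and $F_\infty^{\pm1}$ have polynomial growth by the preceding paragraph. On overlaps, these solutions differ by right factors which are holomorphic in $\zeta$. They thus define a holomorphic vector bundle on the Riemann sphere. By the Birkhoff--Grothendieck theorem, this bundle is a direct sum of line bundles $\mathcal O(k_i)$. It therefore has a frame over $\Cm$ which is meromorphic at infinity. This frame is an invertible global solution $F_0$, and $F_0^{\pm1}$ have polynomial growth.

Expand $D_z+a=P_0+(z-z_0)P_1+(z-z_0)^2P_2$. The remaining equations are
\[
P_0F_j=-P_1F_{j-1}-P_2F_{j-2},\qquad j\ge1,\quad F_{-1}:=0.
\]
By induction, the right-hand side belongs to $\T$. Since $P_0(F_0W)=F_0D_{z_0}W$, the first paragraph provides a solution $F_j$ with $F_j,\nabla F_j\in\T$.
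\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghost}]
Let $G=U_\A$ and $H=G^{-1}$. Then $H^T=U_{-\A^T}$, and $S_{-\A^T}\equiv I$. By Theorem~\ref{thm:backlund}, both $G$ and $H$ are rational in $z$, with bounded continuous coefficients. There are thus an integer $\nu$ and a finite set $Z\subset(\Cm\cup\{\infty\})\setminus\Tm$ such that, for every $x$, the poles of $G(x,\cdot)$ and $H(x,\cdot)$ lie in $Z$ and have order at most $\nu$. The identities
\[
GH=I,\qquad (D_z+a)G=0,\qquad D_zH=Ha
\]
extend to all $z\in\Cm\setminus Z$. For $|z|\ne1$, ellipticity gives $G,H\in W^{1,p}_{loc}$. By interpolation in $z$, all their coefficients belong to $W^{1,p}_{loc}$.

\medskip\noindent
{\bf Step 1: polynomial data at each pole.} Let $z_0\in Z$ with $|z_0|<1$, and take $F$ from Lemma~\ref{lem:formal} with $N=2\nu$. Expand
\[
\Gamma:=(z-z_0)^\nu HF=\sum_{j\ge0}\Gamma_j(x)(z-z_0)^j.
\]
Each $\Gamma_j$ has polynomial growth, and
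\[
D_z\Gamma=(z-z_0)^\nu H(D_z+a)F=O((z-z_0)^{2\nu}).
\]
For $j<2\nu$, this reads $D_{z_0}\Gamma_j=-2z_0\partial\Gamma_{j-1}-\partial\Gamma_{j-2}$, and so $D_{z_0}^{j+1}\Gamma_j=0$. Since $D_{z_0}$ is elliptic, the Fourier transform of $\Gamma_j$ is supported at the origin. Hence $\Gamma_j$ is a polynomial in $x,\bar x$ for $j<2\nu$.

The points of $Z$ outside the unit disc are treated in the same way, with $z$ replaced by $1/z$ and $\partial,\db$ exchanged. Indeed,
\[
z^{-2}(D_z+a)=\partial+z^{-2}\db+A_1+z^{-1}A_0+z^{-2}A_{-1}.
\]

\medskip\noindent
{\bf Step 2: a linear system.} Let $\mathcal M$ be the finite dimensional space of rational matrix functions of $z$ whose poles lie in $Z$ and have order at most $\nu$. Fix $x$, and let $M\in\mathcal M$. Since $F_0(x)$ is invertible, $MH(x,\cdot)$ is regular at $z_0$ if and only if
\begin{equation}\label{eq:system}
(z-z_0)^\nu M(z)\,\Gamma(x,z)=O((z-z_0)^{2\nu}).
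\end{equation}
By Step 1, these are linear equations for $M$ whose coefficients are polynomials in $x,\bar x$.

Impose \eqref{eq:system} at every point of $Z$, together with $M(1)=I$, and write the resulting system as $T(x)M=e$. It states that $MH(x,\cdot)$ has no poles on the Riemann sphere, and so equals the constant $H(x,1)$. Its unique solution is therefore
\[
\Psi(x,\cdot):=G(x,1)^{-1}G(x,\cdot).
\]
Consequently $T(x)$ is injective for every $x$, and $\Psi=(T^*T)^{-1}T^*e$. This is rational in $(\operatorname{Re}x,\operatorname{Im}x)$, and its denominator $\det T^*T$ never vanishes.

\medskip\noindent
{\bf Step 3: conclusion.} Put $g:=G(\cdot,1)$. Then $G=g\Psi$, and $(X+\A)G=0$ becomes
\[
g^{-1}Xg+g^{-1}\A g=-(X\Psi)\Psi^{-1}.
\]
This shows that $Xg$ is continuous for every direction $z$, so $g\in C^1$. It also shows that the right-hand side has degree at most one. Its three coefficients are determined by its values at three points of $\Tm$, and are therefore rational.
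\end{proof}

\section{Examples and concluding comments}\label{sec:examples}

The following examples are the classical one-soliton pairs (see \cite{Ward,Novikov,DTU}). For $m\ge1$, let $\varpi(x)$ be the orthogonal projection of $\Cm^2$ onto the line spanned by $(x^m,1)^T$. It tends to $\varpi_\infty=\mathrm{diag}(1,0)$ at infinity, and $|\nabla\varpi|=O(|x|^{-m-1})$. Since the spanning vector is holomorphic in $x$, we have $(\db\varpi)\varpi=0$ and $(\partial\varpi)\varpi=\partial\varpi$. It follows that
\[
G:=\big(\varpi+z^{-1}(I-\varpi)\big)\big(\varpi_\infty+z(I-\varpi_\infty)\big)
\]
tends to $I$ at infinity and solves $(X+\A_m)G=0$, where
\[
\A_m:=(1-z)\,\partial\varpi+(z^{-1}-1)\,\db\varpi.
\]
Thus $\A_m$ is a smooth $\mathfrak{su}(2)$-valued pair with $\A_m=O(|x|^{-m-1})$ and $S_{\A_m}\equiv I$. Its Higgs field $\partial\varpi-\db\varpi$ is not identically zero, so it is not gauge equivalent to the zero pair.

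We close with two comments.
\begin{itemize}
\item[(i)] These examples show that rapid decrease cannot be replaced by any fixed polynomial rate in Theorem~\ref{thm:support}. Conversely, that theorem shows that no choice of gauge makes a nontrivial ghost rapidly decreasing.
\item[(ii)] Theorem~\ref{thm:backlund} describes the fibers of the transform which contain a small pair. We do not describe the fibers through arbitrary large pairs when their difference decays only polynomially. The smallness of $\B$ enters only through Lemma~\ref{lem:circle}.
\end{itemize}

\end{document}
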